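\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{No contact for an undamped beam over a Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

We study the gap between a rigid wall and a perfectly elastic beam when it is filled with a two-dimensional viscous incompressible fluid. We prove that the gap cannot close in finite time. The result holds for every weak solution of finite energy, with data of any size, and needs no damping in the beam. For the unforced periodic problem the lower bound on the gap is uniform in time, and the known weak and strong solutions are therefore global and free of contact.

\section{Introduction}

Weak solutions for a viscous fluid bounded by an elastic plate were constructed by Chambolle-Desjardins-Esteban-Grandmont [5] and Grandmont [7], and for a two-dimensional model of blood flow by Muha-\v{C}ani\'c [10]. These solutions exist until the elastic boundary touches the opposite side of the domain. Whether it ever does is a separate question. For a rigid disk above a wall the answer is no, by work of Hillairet [9]. A beam is harder to treat, because it can change shape to let the fluid out.

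The main result on this question is due to Grandmont-Hillairet [8]:
\begin{quote}
If the beam equation contains a damping term $-\gamma h_{xxt}$ with $\gamma>0$, then strong solutions of the two-dimensional periodic problem have no contact in finite time, and they are global.
\end{quote}
They test the equations with the curvature $h_{xx}$. The inertia of the beam then produces the term $\int h_{xt}^2$ with the wrong sign, and the damping is what controls it. When $\gamma=0$ the energy gives only half a derivative of $h_t$.

For the undamped beam, Casanova-Grandmont-Hillairet [4] built global weak solutions in a framework that allows contact, and Schwarzacher-Su [11] proved that strong solutions with large data persist up to the first contact. Breit-Roy [2], for compressible fluids, and Bukal-Kukavica-Li-Muha [3], in three dimensions, excluded contact under additional regularity hypotheses on the solution. To our knowledge the following question has remained open:
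\begin{quote}
Can an undamped beam reach the wall in finite time?
\end{quote}

In this paper we show that it cannot. We assume nothing beyond the energy bounds. The result covers periodic beams, and also channels with any conditions at the two ends that keep the energy finite and the ends open.

The starting point is the argument of C\'ordoba-Fefferman [6] against sharp fronts. They express the motion of a curve carried by the flow through the values of the stream function on it. The area between two such curves is then governed by the difference of the stream function across the gap, which is small when the gap is thin. They turn this into a bound on the thickness by assuming that the collapse is semi-uniform, meaning that the thickness is comparable along the front.

Here the two curves are the wall and the beam. The bending energy makes the gap $h$ semi-uniform on intervals of length $h^{2/3}$. The stream function controls the inertia of the beam at all wavelengths larger than $h^{3/4}$. Since $h^{3/4}\ll h^{2/3}$, there is room to smooth the slope $h_x$ at the variable scale $h^{3/4}$ and to use the result as a multiplier. This multiplier is the new ingredient. The cubic test field and the functional $\int h^{-1}$ are taken from [8], and the latter is the entropy of Bernis-Friedman [1] for thin films.

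We consider the following system.

\begin{center}
\underline{The Fluid--Beam Equations}
\end{center}

Let $I$ be $\T=\mathbb{R}/\mathbb{Z}$ or $(0,1)$. The fluid occupies $\Omega(t)=\{(x,y):x\in I,\ 0<y<h(x,t)\}$, and its velocity $u=(u_1,u_2)$ and pressure $p$ satisfy
\begin{equation}\label{fluid}
\begin{gathered}
\rho_f(u_t+u\cdot\nabla u)+\nabla p=\mu\Delta u+f,\qquad \operatorname{div}u=0,\\
u(x,0,t)=0,\qquad u(x,h(x,t),t)=(0,h_t(x,t)).
\end{gathered}
\end{equation}
With $\sigma=\mu(\nabla u+\nabla u^T)-p\,\mathrm{Id}$, the beam obeys
\begin{equation}\label{beam}
\rho_sh_{tt}+\alpha h_{xxxx}-\beta h_{xx}-\gamma h_{xxt}=g-e_2\cdot\sigma(-h_x,1)\big|_{y=h}.
\end{equation}
The coefficients satisfy $\rho_f,\rho_s,\mu,\alpha>0$ and $\beta,\gamma\ge0$, and $f,g$ are given forces. The case of interest is $\gamma=0$. We write $h_0=h(\cdot,0)$.

\begin{center}
\underline{Weak Solutions}
\end{center}

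We write $\|\cdot\|$ for the $L^2$ norm on $I$ or on $\Omega(t)$, and $D(t)=\|\nabla u\|^2$. A pair $(u,h)$ is a \emph{weak solution} on $[0,T)$, $T\le\infty$, if the following three conditions hold.

(i) The quantity
\[
E=\operatorname*{ess\,sup}_{0<t<T}\big(\|u\|+\|h_t\|+\|h\|_{H^2}\big)+\Big(\int_0^TD\,dt\Big)^{1/2}+\int_0^T\big(\|f\|+\|g\|\big)\,dt
\]
is finite. In particular $h$ is continuous.

(ii) We have $h>0$ on $\bar I\times[0,T)$. For almost every $t$, the field $u$ is divergence free and satisfies the boundary conditions in (\ref{fluid}).

(iii) Let $w$ be a smooth divergence free field that vanishes near $y=0$ and equals $(0,d(x,t))$ near $y=h$. If $I=(0,1)$, let $w$ also vanish near $x=0$ and $x=1$. Then $M=\rho_f\int_\Omega u\cdot w+\rho_s\int_Ih_td$ satisfies, in the sense of distributions,
\begin{equation}\label{weak}
\begin{split}
M'={}&\int_\Omega\big(\rho_f\,u\cdot(w_t+u\cdot\nabla w)-\mu\nabla u:\nabla w+f\cdot w\big)\\
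&+\int_I\big(\rho_sh_td_t-\alpha h_{xx}d_{xx}-\beta h_xd_x+\gamma h_td_{xx}+gd\big).
\end{split}
\end{equation}

For these test fields $\int_\Omega\nabla u^T:\nabla w=0$, because $u_1=0$ on the beam. So (\ref{weak}) agrees with the formulation in terms of $\sigma$. In the periodic case $\int h$ is conserved, and the usual energy inequality bounds $E$ in terms of the initial data and $\int_0^T(\|f\|+\|g\|)\,dt$.

\section{Results}

Let $(u,h)$ be a weak solution. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on $E$ and the coefficients. Note that $h+|h_x|\le C$. Integrals without a domain are over $I$.

The stream function $\psi=\int_0^yu_1\,dy$ satisfies $u=(\psi_y,-\psi_x)$. Its difference across the gap is
\[
q(x,t)=\psi(x,h(x,t),t).
\]
On the beam $\psi_y=0$ and $\psi_x=-h_t$, so
\begin{equation}\label{flux}
h_t+q_x=0.
\end{equation}
This is the identity of [6] for a transported graph. Poincar\'e's inequality on vertical segments gives
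\begin{equation}\label{poinc}
\int\frac{q^2}{h^3}\le D,\qquad\int\frac{h_t^2}{h}\le D,\qquad\int_\Omega\frac{|u|^2}{h^2}\le D.
\end{equation}
Extend $u$ by zero to $y<0$, and flatten the beam by the bi-Lipschitz map $(x,y)\mapsto(x,y-h)$. Ladyzhenskaya's inequality then gives, with constants independent of $\min h$,
\begin{equation}\label{lady}
\|u\|_{L^4}^2\le C\|u\|\,\|u\|_{H^1}\le CD^{1/2}.
\end{equation}

Now take $I=\T$. For $|s|\le1$ we have $0<h(x+s)\le h(x)+sh_x(x)+C|s|^{3/2}$. Choose $s$ with sign opposite to $h_x(x)$ and with $|s|=c\,h(x)^{2/3}$. This gives
\begin{equation}\label{semi}
|h_x|\le Ch^{1/3}.
\end{equation}
Thus $h^{2/3}$ is Lipschitz, and $h$ changes by at most a factor of two on an interval of length $c\,h(x)^{2/3}$ around any point $x$. In this sense the gap is semi-uniform. Set
\[
S(t)=\int\frac{dx}{h}.
\]
Using the interval around a minimum of $h$, together with $h\le C$ and (\ref{flux}), we obtain
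\begin{equation}\label{S}
\min_xh\ge c\,S^{-3},\qquad S\ge c,\qquad S'=2\int\frac{qh_x}{h^3}.
\end{equation}
It is therefore enough to bound $S$.

\begin{Thm}
For a periodic weak solution on $[0,T)$, $T\le\infty$, there is $\delta>0$ such that
\[
h(x,t)\ge\delta\qquad\text{for all }x\in\T,\ t\in[0,T).
\]
The constant $\delta$ depends only on $E$, $\min h_0$ and the coefficients. It does not depend on $T$.
\end{Thm}

\noindent Proof: We divide the argument into five steps.

\medskip
\noindent\emph{Step 1. The test field.} Let $B(x,t)$ satisfy $B\in L^\infty H^3$ and $B_t\in L^\infty H^1$ on compact time intervals. With $s=y/h$ and $\chi(s)=3s^2-2s^3$, put
\[
\varphi=B\chi(s),\qquad w=(\varphi_y,-\varphi_x),\qquad d=-B_x,
\]
\[
\theta=\varphi_t-B_t=B_t\,(\chi(s)-1)-\frac{Bh_t}{h}\,s\chi'(s).
\]
We claim that (\ref{weak}) holds for this pair, provided $\int_\Omega u\cdot w_t$ is read as
\begin{equation}\label{wt}
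-\int_\Omega\big(u_2B_{xt}+\theta\Delta\psi\big).
\end{equation}

To see this, work on a compact time interval, where $h$ has a positive lower bound. Let $B^n$ be a mollification of $B$ in $(x,t)$. Let $h^n<h$ be a mollification of $h$ minus a small constant, with $h^n\to h$ uniformly. Extend $\chi$ by $1$ for $s\ge1$. Choose smooth $\chi^n$ that vanish near $0$, equal $1$ for $s\ge1$, are bounded in $C^2$, and converge to $\chi$ in $C^2$ locally uniformly away from $s=0,1$.

Then $\varphi^n=B^n\chi^n(y/h^n)$ gives an admissible test field $w^n$. The function $\theta^n=\varphi^n_t-B^n_t$ vanishes near the beam, and $\nabla\psi=0$ on the wall. Green's formula therefore shows that $\int_\Omega u\cdot w^n_t=\int_\Omega\nabla\psi\cdot\nabla\varphi^n_t$ has the form (\ref{wt}). We have the convergences
\[
\varphi^n\to\varphi\ \text{ in }L^2_tH^2,\qquad\theta^n\to\theta\ \text{ in }L^2_tL^2,
\]
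\[
B^n\to B\ \text{ in }L^2_tH^3,\qquad B^n_t\to B_t\ \text{ in }L^2_tH^1.
\]
Also $|u|^2\in L^2_tL^2$ by (\ref{lady}). Every term passes to the limit, and the claim follows.

Next, $\nabla u:\nabla w=\psi_{yy}\varphi_{yy}+2\psi_{xy}\varphi_{xy}+\psi_{xx}\varphi_{xx}$. Since $\psi_y$ vanishes at $y=0$ and $y=h$, and $\chi'''=-12$,
\[
\int_0^h\psi_{yy}\varphi_{yy}\,dy=-\int_0^h\psi_y\varphi_{yyy}\,dy=\frac{12\,qB}{h^3}.
\]
Hence (\ref{weak}) becomes
\begin{equation}\label{id}
\begin{split}
M'={}&-12\mu\int\frac{qB}{h^3}+\alpha\int h_{xx}B_{xxx}+\beta\int h_xB_{xx}\\
&-\gamma\int h_tB_{xxx}-\rho_s\int h_tB_{xt}+R,
\end{split}
\end{equation}
where
\[
\begin{split}
R={}&-\mu\int_\Omega(2\psi_{xy}\varphi_{xy}+\psi_{xx}\varphi_{xx})+\rho_f\int_\Omega\big(u\cdot(u\cdot\nabla w)-u_2B_{xt}-\theta\Delta\psi\big)\\
&+\int_\Omega f\cdot w-\int gB_x.
\end{split}
\]

Let $X=\|\varphi_{xy}\|^2+\|\varphi_{xx}\|^2$. In the convective term we use $|\varphi_{yy}|\le C|B|h^{-2}$ with (\ref{poinc}), and we use (\ref{lady}) for the other second derivatives of $\varphi$. The term $u_2B_{xt}$ is handled by (\ref{poinc}). This gives
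\begin{equation}\label{R}
\begin{split}
|R|\le{}&CD^{1/2}\big(X^{1/2}+\|h^{3/2}B_{xt}\|+\|\theta\|\big)+C\|B\|_\infty D\\
&+\|f\|\,\|w\|+\|g\|\,\|B_x\|.
\end{split}
\end{equation}
Differentiating $\varphi$, we find
\[
|\varphi_{xy}|\le C\Big(\frac{|B_x|}{h}+\frac{|Bh_x|}{h^2}\Big),\qquad
|\varphi_{xx}|\le C\Big(|B_{xx}|+\frac{|B_xh_x|+|Bh_{xx}|}{h}+\frac{|B|h_x^2}{h^2}\Big).
\]
Integration in $y$ then yields
\begin{equation}\label{X}
X\le C\int\Big(B_{xx}^2+\frac{B_x^2}{h}+\frac{B^2h_x^2}{h^3}+\frac{B^2h_{xx}^2}{h}\Big),
\end{equation}
and in the same way, using (\ref{poinc}),
\begin{equation}\label{wtheta}
\|w\|^2\le C\int\Big(\frac{B^2}{h}+B_x^2\Big),\qquad\|\theta\|^2\le C\big(\|B_t\|^2+\|B\|_\infty^2D\big).
\end{equation}

\medskip
\noindent\emph{Step 2. The smoothing length.} For a small constant $\kappa>0$ define
\[
\ell=\kappa^{1/4}h^{3/4},\qquad[z]^2=\|z\|^2+\|\ell^2z_{xx}\|^2\quad\text{for }z\in H^2(\T).
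\]
Until $\kappa$ is fixed, the constants do not depend on it. By (\ref{semi}),
\begin{equation}\label{ell}
\ell+|\ell_x|\le C\kappa^{1/4},
\end{equation}
and we take $\kappa$ so small that the right side is at most $1$. We have
\[
\|\ell z_x\|^2=-\int\ell^2zz_{xx}-2\int\ell\ell_xzz_x,\qquad
\sup\ell z^2\le\int\big(\ell z^2+|(\ell z^2)_x|\big).
\]
These imply the interpolation inequality
\begin{equation}\label{interp}
\|\ell z_x\|+\|\ell^{1/2}z\|_\infty\le C[z].
\end{equation}

Now write $(\ell^4z)_{xx}=\ell^4z_{xx}+\ell^2K$, where
\[
K=8\ell\ell_xz_x+\kappa^{1/2}\big(3h^{1/2}h_{xx}+6h^{-1/2}h_x^2\big)z.
\]
We have $h^{-1/2}h_x^2\le C$ by (\ref{semi}), and $\kappa^{1/2}h^{1/2}\le C\kappa^{3/8}\ell^{1/2}$. Since $\|h_{xx}\|\le C$, it follows from (\ref{ell}) and (\ref{interp}) that $\|K\|\le C\kappa^{1/4}[z]$. So for small $\kappa$,
\begin{equation}\label{coer}
\int\big(z^2+z_{xx}(\ell^4z)_{xx}\big)\ge\tfrac12[z]^2.
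\end{equation}
Likewise, by (\ref{ell}) and (\ref{interp}), for small $\kappa$,
\begin{equation}\label{comm}
\Big|\int(\ell^4)_xz_xz_{xx}\Big|\le C\kappa^{1/4}\|\ell z_x\|\,\|\ell^2z_{xx}\|\le\tfrac12[z]^2.
\end{equation}

We fix $\kappa$, depending only on $E$ and the coefficients, so that (\ref{coer}) and (\ref{comm}) hold and $\beta\ell^2\le\alpha/2$. From now on the constants may depend on $\kappa$.

The reason for the exponent $3/4$ is that $\ell^4=\kappa h^3$ is the weight in the first inequality of (\ref{poinc}). Together with (\ref{flux}), this gives
\begin{equation}\label{key}
\Big|\int h_tz_x\Big|=\Big|\int qz_{xx}\Big|\le CD^{1/2}[z]\qquad\text{for all }z\in H^2(\T).
\end{equation}

\medskip
\noindent\emph{Step 3. The multiplier.} At each time let $b\in H^2(\T)$ be the minimizer of $\int\big(b_{xx}^2+\ell^{-4}(h_x-b)^2\big)$, and let $N(t)$ be the minimum value. With $r=h_x-b$, we have $b\in H^4$ and
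\begin{equation}\label{b}
b+\ell^4b_{xxxx}=h_x,\qquad r=\ell^4b_{xxxx},\qquad N=\int\Big(b_{xx}^2+\frac{r^2}{\ell^4}\Big).
\end{equation}
In particular, with no error term,
\begin{equation}\label{N}
\int h_{xx}b_{xxx}=-\int(b+r)\,b_{xxxx}=-N.
\end{equation}

Multiply the first equation in (\ref{b}) by $-b_{xx}$ and integrate. The result is
\[
[b_x]^2+\int(\ell^4)_xb_{xx}b_{xxx}=\int h_{xx}b_x,
\]
so $[b_x]\le C$ by (\ref{comm}). Since $\int r\ell^{-4}=0$, the function $b$ equals $h_x$ at some point. Therefore
\begin{equation}\label{b1}
\|b\|_\infty+[b_x]\le C.
\end{equation}
The function $b_x$ has mean zero, and $|\int b|=|\int r|\le CN^{1/2}$. So we also have
\begin{equation}\label{b2}
\|b\|_\infty+\|b_x\|_\infty\le CN^{1/2}.
\end{equation}

We turn to $b_t$. The equation for $b$ can be written as
\[
(\partial_x^4+\ell^{-4})\,b=-\frac1{2\kappa}(h^{-2})_x.
\]
On a compact time interval, the operator on the left is uniformly invertible from $H^2$ to $H^{-2}$ and depends on $t$ in a Lipschitz way. The right side is Lipschitz in $t$ with values in $H^{-1}$. Hence $b\in L^\infty H^4$ and $b_t\in L^\infty H^2$ on such intervals, and Step 1 applies to $B=b$.

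Differentiating in time gives, in $H^{-2}$,
\[
(\partial_x^4+\ell^{-4})\,b_t=\ell^{-4}\Big(h_{xt}-\frac{3h_t}{h}\,r\Big).
\]
Test this with $\ell^4b_t\in H^2$ and use (\ref{coer}):
\[
\tfrac12[b_t]^2\le\Big|\int h_tb_{xt}\Big|+3\,\|h_t\|\,\Big\|\frac r{\ell^2}\Big\|\,\Big\|\frac{\ell^2}{h}\,b_t\Big\|_\infty.
\]
The first term on the right is estimated by (\ref{key}). For the second, $\ell^2/h=\kappa^{1/2}h^{1/2}\le C\ell^{1/2}$, so (\ref{interp}) applies. We conclude that
\begin{equation}\label{bt}
[b_t]\le C\big(D^{1/2}+N^{1/2}\big).
\end{equation}

\medskip
\noindent\emph{Step 4. The remainder.} We take $B=b$ and show that
\begin{equation}\label{XSN}
\int\Big(b_{xx}^2+\frac{b_x^2}{h}+\frac{b^2h_x^2}{h^3}+\frac{b^2h_{xx}^2}{h}\Big)\le CSN.
\end{equation}
The first term is at most $N\le CSN$. By (\ref{b2}),
\begin{equation}\label{easy}
\int\frac{b^2+b_x^2}{h}\le CSN,
\end{equation}
which bounds the second term.

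Call the third term $Y$. By (\ref{b1}) we have $\int b^2r^2h^{-3}\le CN$. Since $b=h_x-r$, it follows that $\int b^4h^{-3}\le2Y+CN$. Substitute $h_x=b+r$ in one factor of $Y$ and integrate by parts:
\[
Y=\frac32\int\frac{b^2b_x}{h^2}+\int\frac{b^2h_xr}{h^3}\le C(Y+N)^{1/2}(SN)^{1/2}+CY^{1/2}N^{1/2}.
\]
Thus $Y\le CSN$.

For the fourth term, $\|h_{xx}\|\le C$, and by (\ref{easy}) and the bound on $Y$,
\[
\sup\frac{b^2}{h}\le\int\Big(\frac{b^2}{h}+\frac{2|bb_x|}{h}+\frac{b^2|h_x|}{h^2}\Big)\le CSN+Y^{1/2}\Big(\int\frac{b^2}{h}\Big)^{1/2}\le CSN.
\]
This proves (\ref{XSN}), and so $X\le CSN$ by (\ref{X}).

Since $h^{3/2}\le C\ell$, the estimates (\ref{wtheta}), (\ref{interp}), (\ref{b1}) and (\ref{bt}) give
\[
\|w\|\le CS^{1/2},\qquad\|h^{3/2}b_{xt}\|+\|\theta\|\le C\big(D^{1/2}+N^{1/2}\big).
\]
Inserting these in (\ref{R}) and in the definition of $M$, we get
\begin{equation}\label{RM}
|R|\le CD+C(DSN)^{1/2}+C\big(\|f\|+\|g\|\big)S,\qquad|M|\le CS^{1/2}.
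\end{equation}

\medskip
\noindent\emph{Step 5. Conclusion.} We go through the other terms of (\ref{id}). By (\ref{S}), (\ref{poinc}) and $b=h_x-r$, the viscous term is
\[
-12\mu\int\frac{qb}{h^3}=-6\mu S'+12\mu\int\frac{qr}{h^3}\le-6\mu S'+C(DN)^{1/2}.
\]
The bending term equals $-\alpha N$ by (\ref{N}). Since $\beta\ell^2\le\alpha/2$, the tension term is
\[
\beta\int h_xb_{xx}=-\beta\|b_x\|^2+\beta\int rb_{xx}\le\frac\alpha4N.
\]
By (\ref{flux}) and (\ref{poinc}), the damping term is
\[
-\gamma\int h_tb_{xxx}=-\gamma\int\frac{qr}{\ell^4}\le C(DN)^{1/2}.
\]
Finally, by (\ref{key}) and (\ref{bt}), the inertia of the beam contributes
\[
\rho_s\Big|\int h_tb_{xt}\Big|\le CD^{1/2}[b_t]\le CD+C(DN)^{1/2}.
\]
Add these to (\ref{RM}), and use Young's inequality and $S\ge c$:
\begin{equation}\label{final}
\frac d{dt}\big(6\mu S+M\big)+\frac\alpha2N\le C\big(D+\|f\|+\|g\|\big)S.
\end{equation}

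By (\ref{RM}), $|M|\le3\mu S+C$ for almost every $t$. Integrate (\ref{final}) between two such times, let the earlier one tend to $0$, and use the continuity of $S$. For every $t<T$ we obtain
\[
S(t)\le3S(0)+C+C\int_0^t\big(D+\|f\|+\|g\|\big)S\,dt'.
\]
The integral of $D+\|f\|+\|g\|$ over $(0,T)$ is at most $E^2+E$, and $S(0)\le1/\min h_0$. Gr\"onwall's inequality bounds $S$ independently of $T$, and (\ref{S}) gives the theorem. \qed

\medskip
We now combine Theorem 1 with two existence results for the periodic problem with $\gamma=0$ and $f=g=0$. They are used only in the corollary below.

\begin{itemize}
\item By [4], for compatible data $h_0\in H^2$, $h_t(0)\in L^2$, $u(0)\in L^2$ with $\min h_0>0$, there is a solution on $[0,\infty)$ that satisfies the energy inequality and in which $h\ge0$ is allowed to vanish. Before the first zero of $h$ it is a weak solution in our sense.
\item By [11], for sufficiently regular compatible data of any size there is a unique strong solution, and it continues as long as $\min h$ stays bounded away from zero.
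\end{itemize}

The energy is
\[
\mathcal E=\tfrac12\big(\rho_f\|u\|^2+\rho_s\|h_t\|^2+\alpha\|h_{xx}\|^2+\beta\|h_x\|^2\big).
\]

\begin{Cor}
Let $I=\T$ and $f=g=0$.

(a) The solutions of [4] satisfy $\inf_{x,t}h>0$, and the strong solutions of [11] exist for all time.

(b) Suppose that a weak solution on $[0,\infty)$ satisfies $\mathcal E(t)+\mu\int_{t_0}^tD\le\mathcal E(t_0)$ for almost all $t_0<t$, as strong solutions do. Then $\mathcal E(t)$ decays exponentially.
\end{Cor}

\noindent Proof: For (a), apply Theorem 1 up to the first zero of $h$, or up to the maximal time of existence. The energy inequality bounds $E$ by the data, so $h\ge\delta$ up to that time. The time must therefore be infinite.

For (b), let the constants depend also on $\delta$. In Step 1 take the function $B$ of mean zero with $B_x=h-\int h$. Then $\|B\|_{H^3}\le C\|h_{xx}\|$ and $\|B_t\|_{H^1}\le C\|h_t\|\le CD^{1/2}$. Since $h\ge\delta$, (\ref{id})--(\ref{wtheta}) give
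\[
M'\ge\alpha\|h_{xx}\|^2-CD^{1/2}\|h_{xx}\|-CD\ge\frac\alpha2\|h_{xx}\|^2-CD,\qquad|M|\le C\mathcal E.
\]
By (\ref{poinc}), $\mathcal E\le C(D+\|h_{xx}\|^2)$. So for small $\varepsilon>0$ the function $L=\mathcal E-\varepsilon M$ is comparable to $\mathcal E$ and satisfies
\[
L(t)+c\int_{t_0}^tL\le L(t_0)\qquad\text{for almost all }t_0<t.
\]
It follows that $\int_t^\infty L$ decays exponentially. So does $L$, because it is nonincreasing outside a null set. \qed

\medskip
The argument can be localized in $x$. The next theorem applies, for example, to a clamped beam over a closed box, or over a channel through which fluid is pumped.

\begin{Thm}
Consider a weak solution with $I=(0,1)$ and $T<\infty$, and suppose that $h(0,t)\ge h_*$ and $h(1,t)\ge h_*$ for some $h_*>0$. Then there is $\delta>0$ such that
\[
h(x,t)\ge\delta\qquad\text{for all }x\in[0,1],\ t\in[0,T).
\]
The constant $\delta$ depends only on $E$, $\min h_0$, $h_*$, $T$ and the coefficients.
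\end{Thm}

\noindent Proof: Let the constants depend also on $h_*$. Since $|h_x|\le C$, there is a fixed closed interval $J\subset(0,1)$ such that $h\ge h_*/2$ outside $J$. Choose $\zeta,\zeta_0\in C_c^\infty(0,1)$ with values in $[0,1]$, such that $\zeta=1$ on $J$ and $\zeta_0=1$ near the support of $\zeta$. Regard
\[
\tilde h=\zeta_0h+1-\zeta_0
\]
as a function on $\T$. It is bounded in $H^2(\T)$ and comparable to $h$, and it equals $h$ near the support of $\zeta$.

Define $S,\ell,b,r,N$ with $\tilde h$ in place of $h$. Then $\ell\ge c$ outside $J$. By (\ref{flux}),
\[
\int\tilde h_tz_x=\int q\,(\zeta_0z_{xx}+\zeta_0'z_x),
\]
and $\zeta_0'=0$ on $J$, so (\ref{key}) holds for $\tilde h$. Steps 2 and 3 and the proof of (\ref{XSN}) use only (\ref{key}), the bound on $\|h_t\|$, and the fact that $h$ is positive and bounded in $H^2(\T)$. They therefore hold for $\tilde h$.

In Step 1 take $B=\zeta b$. The difference $e=B-b$ vanishes on $J$. Outside $J$, (\ref{interp}) and (\ref{b1}) bound $b$ in $H^3$, and $b_{xxxx}=r/\ell^4$ is bounded. Hence
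\[
\|e\|_{H^4}\le C,\qquad\|e_t\|_{H^2}\le C[b_t].
\]

We compare the terms of (\ref{id}) with those of Step 5. First,
\[
S'=-\int q\,(\zeta_0\tilde h^{-2})_x=2\int_J\frac{qh_x}{h^3}+O(D^{1/2}).
\]
Since $B=h_x-r$ on $J$, the viscous term is $-6\mu S'+O\big(D^{1/2}(1+N^{1/2})\big)$. The bending term is
\[
-\alpha\int\tilde h_x\,(b+e)_{xxxx}=-\alpha N+O(1).
\]
The tension term is $O(1+N^{1/2})$. The damping term is $-\gamma\int qB_{xxxx}=O\big(D^{1/2}(1+N^{1/2})\big)$. The inertia term is $-\rho_s\int qB_{xxt}=O(D^{1/2}[b_t])$.

In (\ref{X}), the integral over $J$ is bounded by (\ref{XSN}), and the rest is $O(1)$. So $X\le C(SN+1)$. The bounds on $\|w\|$, $\|\theta\|$, $\|h^{3/2}B_{xt}\|$ and $M$ are the same as in Step 4. In place of (\ref{final}) we get
\[
\frac d{dt}\big(6\mu S+M\big)+\frac\alpha2N\le C\big(1+D+\|f\|+\|g\|\big)S.
\]
Gr\"onwall's inequality bounds $S$ on $[0,T)$. Then $\tilde h\ge cS^{-3}$ gives the lower bound for $h$. \qed

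\medskip
Both theorems also hold when $y=0$ is an axis of symmetry between two elastic walls, which is the geometry of [10]. There the condition on $y=0$ is $u_2=\partial_yu_1=0$, and test fields need only satisfy $w_2=0$ on that line. Three changes are needed.

First, in (\ref{poinc}) and (\ref{lady}) we use that $u_1$ vanishes on the beam, and we extend $u_1$ by zero above it. Second, we take $\chi(s)=(3s-s^3)/2$ and smooth it only near $s=1$. Since $\chi''(0)=0$, the viscous computation goes through with $3$ in place of $12$. Third, (\ref{wt}) gains the term $\int u_1(x,0)B_t\,dx$. This is at most $CD^{1/2}\|B_t\|$ and is treated like the term containing $\theta$.

The proofs depend on (\ref{semi}). They do not cover a string ($\alpha=0$) or a plate over a three-dimensional fluid.

\end{document}
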